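\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\l{\lambda}
\def\a{\alpha}
\def\b{\beta}
\def\t{\theta}
\def\G{\Gamma}

\title[Gibbs measures and Whittaker functions]{Gibbs measures on infinite triangular arrays and class-one Whittaker functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random infinite triangular arrays in which, given any row, the earlier rows are
distributed according to the integrand in Givental's formula for the $GL(N,\R)$ Whittaker function.
We determine all such arrays. The extreme ones correspond to the functions $F$ for which
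$F(\l_1)\cdots F(\l_N)$ is a positive mixture of Whittaker functions for every $N$. We show that
these are the convergent products of a Gaussian factor and of gamma functions, in which either the
Gaussian factor is non-degenerate or there are infinitely many gamma factors. This is the positive
temperature counterpart of the theorems of Schoenberg, Pickrell and Olshanski--Vershik, and the
Whittaker counterpart of Kerov's conjecture. The gamma factors are found by viewing the first column
of the array as a random walk with drift, weighted by an exponential functional.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a random infinite Hermitian matrix whose law is invariant under conjugation by $U(N)$
for every $N$. The eigenvalues of its upper left corners form an infinite interlacing array and, given
the $N$th row of this array, the earlier rows are uniformly distributed. Pickrell~\cite{pic} and
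Olshanski and Vershik~\cite{ov} found all the ergodic laws. Under each of them the diagonal entries
of $Y$ are independent and identically distributed, and the Laplace transforms which occur are
\begin{equation}\label{pf}
e^{c\l+t\l^2/2}\prod_j\frac{e^{-a_j\l}}{1-a_j\l},\qquad c,a_j\in\R,\quad t\ge0,\quad \sum_j a_j^2<\infty .
\end{equation}
This is Schoenberg's list~\cite{sch} of P\'olya frequency laws.

Now replace each interlacing constraint $u\le v$ by the weight $\exp(-e^{u-v})$. The volume of the set
of arrays with $N$th row $x$ becomes Givental's integral~\cite{giv} for the class-one Whittaker
function $\psi_0(x)$. The uniform law becomes a probability measure $\sigma^x$, and the role of the
diagonal entries is taken by the differences $X_k$ between consecutive row sums. We call the law of an
infinite array a \emph{Gibbs measure} if, for every $N$, the conditional law of the earlier rows given
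that the $N$th row equals $x$ is $\sigma^x$. This property is the source of the exact formulas for
directed polymers at positive temperature. It was found by O'Connell~\cite{noc} for the Brownian
polymer of~\cite{oy}, where the $X_k$ are Gaussian. It was found in~\cite{cosz,osz}, for arrays of
finite depth, for the log-gamma polymer of~\cite{sep}, where the $X_k$ are sums of logarithms of
independent inverse gamma variables. Borodin and Corwin~\cite{bc} obtained both families as limits of
Macdonald processes. One is led to ask whether there are any other examples.

For the neighbouring families of special functions, questions of this kind have been answered. The
Schur case is the theorem of Aissen, Schoenberg, Whitney and Edrei~\cite{asw,ed} and of
Thoma~\cite{th}. Jack polynomials were treated by Okounkov and Olshanski~\cite{oo}, and the
$\beta$-deformation of~\eqref{pf} by Assiotis and Najnudel~\cite{an}. The closest result is Matveev's
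proof~\cite{mat} of Kerov's conjecture, which lists the non-negative specialisations of Macdonald
symmetric functions, and in particular of $q$-Whittaker functions. Whittaker functions arise from these
in a scaling limit $q\to1$, but the completeness of a list does not pass to such a limit. As far as we
know, the Whittaker case has remained open.

We settle it here. For $\t>0$, let $\gamma_\t$ be a gamma variable with parameter $\t$, and let
\[
G_\t(\l)=\frac{\G(\t+\l)}{\G(\t)}\,e^{-\l\G'(\t)/\G(\t)}
\]
be the Laplace transform of $\log\gamma_\t-\E\log\gamma_\t$. We prove that the extreme Gibbs measures
are those under which the $X_k$ are independent with common Laplace transform
\begin{equation}\label{list}
e^{c\l+t\l^2/2}\prod_iG_{\a_i}(\l)\prod_jG_{\b_j}(-\l),\qquad
\sum_i\frac1{\a_i}+\sum_j\frac1{\b_j}<\infty,
\end{equation}
where $c\in\R$, $t\ge0$, $\a_i,\b_j>0$, and either $t>0$ or there are infinitely many gamma factors. No
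moment or regularity assumption is made. Thus every extreme Gibbs measure is assembled from the Brownian
and log-gamma examples and their mirror images.

Our starting point is an idea of Baudoin and O'Connell~\cite{bo}. They showed that, after division by
its leading exponential and by gamma factors, a Whittaker function is the Laplace transform of a family
of exponential functionals of a Brownian motion with drift. This transform tends to one at infinity in
the Weyl chamber, and weighting by the functionals produces a conditioned process. We apply the same
idea inside the array, with the row index as time. After tilting by $e^{\t X_1}$, the first column is a
random walk with log-gamma steps, weighted by an exponential functional. As $\t$ increases to the
abscissa of convergence of the Laplace transform of $X_1$, the column escapes to infinity and the weight
tends to one. What is left is a new Gibbs measure, with one gamma factor fewer.

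When all gamma factors have been removed we have an entire function $F$. We show that the Taylor
coefficients of $F(\l+1)/F(\l)$ form a totally positive sequence, so that $F$ is Gaussian up to a
periodic factor. The periodic factor is invisible to integer moments, and we exclude it using the FKG
inequality and a resampling of one deep row.

Several ingredients have precedents. Removing the nearest pole is a step in both~\cite{asw}
and~\cite{mat}. The computation of moments by difference operators is the method of~\cite{bc}. A link
between totally positive Toeplitz matrices and the critical points of Givental's integrand was found by
Rietsch~\cite{ri}. The resampling of a row is a probabilistic form of the geometric Bender--Knuth
involution, as described in~\cite{osz}.

The paper is organised as follows. In section 2 we express Whittaker functions through an exponential
functional of the first column, and draw some consequences. In section 3 we describe the extreme Gibbs
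measures by their types and show how to remove a column. Section 4 deals with total positivity and with
entire Laplace transforms. The classification is proved in section 5. In the last section we look at the
case $N=2$, where everything is explicit.

\section{Whittaker functions and exponential functionals}

In this section all arrays have finite depth. For $x\in\R^k$ we write $|x|=x_1+\cdots+x_k$, which may
be negative, and $(\cdot,\cdot)$ is the standard bilinear form.

\subsection{Triangular arrays}

An array of depth $N$ is a sequence $z=(z_1,\ldots,z_N)$ of rows
$z_k=(z_{k,1},\ldots,z_{k,k})\in\R^k$. Its \emph{type} is the vector $X$ with entries
$X_k=|z_k|-|z_{k-1}|$, where $|z_0|=0$. For $x\in\R^{k+1}$ and $y\in\R^k$, set
\[
Q(x,y)=\exp\Big(-\sum_{i=1}^k\big(e^{y_i-x_i}+e^{x_{i+1}-y_i}\big)\Big),\qquad
W(z)=\prod_{k=1}^{N-1}Q(z_{k+1},z_k).
\]
The class-one Whittaker function is given by
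\begin{equation}\label{giv}
\psi_\l(x)=\int_{z_N=x}e^{(\l,X)}\,W(z)\,dz_1\cdots dz_{N-1},\qquad x\in\R^N,\ \l\in\C^N .
\end{equation}
The integral converges absolutely, and $\psi_\l$ is a smooth solution of
\begin{equation}\label{toda}
\frac12\Delta\psi_\l-\sum_{i=1}^{N-1}e^{x_{i+1}-x_i}\psi_\l=\frac12(\l,\l)\psi_\l ;
\end{equation}
see~\cite{giv} and~\cite[Section 2]{noc}. Let $\sigma^x$ be the probability measure on arrays with
$z_N=x$ which has density $W/\psi_0(x)$. By Scheff\'e's lemma, the law of $(z_1,\ldots,z_{N-1})$ under
$\sigma^x$ is continuous in $x$ for the total variation norm. The Laplace transform of $X$ under
$\sigma^x$ is
\[
\phi_\l(x)=\psi_\l(x)/\psi_0(x).
\]
In particular, $|\phi_\l|\le1$ for $\l\in i\R^N$.

\begin{lem}\label{row}
Let $1\le k<N$. Under $\sigma^x$, and given all rows except the $k$th, the variables $X_k+X_{k+1}$ and
$X_j$, $j\ne k,k+1$, are fixed, and
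\[
X_k-X_{k+1}=2(U_1+\cdots+U_k).
\]
Here the $U_i$ are conditionally independent, $U_i$ has conditional density proportional to
$\exp(-2\kappa_i\cosh u)$, and $\kappa_i^2\ge e^{z_{k+1,i+1}-z_{k+1,i}}$.
\end{lem}

\begin{proof}
Write $w,y,v$ for the rows $k-1,k,k+1$. Given $w$ and $v$, the $y_i$ are independent with densities
proportional to $\exp(-p_ie^{y_i}-q_ie^{-y_i})$, where
\[
p_i=e^{-v_i}+\mathbf 1_{i>1}\,e^{-w_{i-1}},\qquad q_i=e^{v_{i+1}}+\mathbf 1_{i<k}\,e^{w_i}.
\]
Put $\kappa_i=\sqrt{p_iq_i}$ and $U_i=y_i-\frac12\log(q_i/p_i)$. For $i<k$ we have
$q_i/p_{i+1}=e^{v_{i+1}+w_i}$, and $q_k/p_1=e^{v_{k+1}+v_1}$. Hence
$\sum_i\log(q_i/p_i)=|v|+|w|$, and $2\sum_iU_i=2|y|-|v|-|w|=X_k-X_{k+1}$.
\end{proof}

Since the $U_i$ are symmetric, $X$ is exchangeable under $\sigma^x$. This is the familiar symmetry of
$\psi_\l$ in $\l$.

\subsection{The first column}

Let $z$ be an array of depth $N+1$ with last row $x=(x_1,x')\in\R\times\R^N$. We describe it by the
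steps of its first column and by the array of depth $N$ which remains when this column is deleted:
\begin{equation}\label{split}
\xi_k=z_{k+1,1}-z_{k,1},\qquad z'_{k,i}=z_{k+1,i+1},\qquad 1\le i\le k\le N .
\end{equation}
If $X'$ is the type of $z'$, then
\begin{equation}\label{types}
X_1=x_1-\xi_1-\cdots-\xi_N,\qquad X_{k+1}=\xi_k+X'_k .
\end{equation}
For $\t>0$, let $\pi_\t$ be the law of $-\log\gamma_\t$. It has density
$\exp(-\t\xi-e^{-\xi})/\G(\t)$ and Laplace transform $\G(\t-\l)/\G(\t)$. Consider the exponential
functional
\[
A=\sum_{k=1}^N\exp\big(z'_{k,1}+\xi_k+\cdots+\xi_N\big)
\]
and its Laplace transform
\[
j_\t(x)=\int\exp(-e^{-x_1}A)\;d\big(\pi_\t^{\otimes N}\otimes\sigma^{x'}\big).
\]
The next proposition is a discrete time form of the representation in~\cite[Sections 2 and 5]{bo}.

\begin{prop}\label{col}
\begin{enumerate}
\item Under the probability measure proportional to $e^{\t X_1}\sigma^x$, the law of $(\xi,z')$ has
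density $\exp(-e^{-x_1}A)/j_\t(x)$ with respect to $\pi_\t^{\otimes N}\otimes\sigma^{x'}$. The total
variation distance between these two laws is at most $1-j_\t(x)$.
\item As $x_1\to\infty$, $j_\t(x)\to1$, uniformly for $(\t,x')$ in compact subsets of
$(0,\infty)\times\R^N$.
\item If $\l\in\C^N$ and $\Re\l_k<\t$ for all $k$, then
\[
\lim_{x_1\to\infty}e^{-\t x_1}\psi_{(\t,\l)}(x)=\psi_\l(x')\prod_{k=1}^N\G(\t-\l_k).
\]
For real $\l$ the limit is increasing.
\end{enumerate}
\end{prop}

\begin{proof}
The terms in $-\log W(z)$ which involve the first column are $e^{z_{k,1}-z_{k+1,1}}=e^{-\xi_k}$ and
$e^{z_{k+1,2}-z_{k,1}}$, for $k\le N$. The latter add up to $e^{-x_1}A$. Using~\eqref{types},
\[
e^{\t X_1+\sum_k\l_kX_{k+1}}\,W(z)=e^{\t x_1}\exp(-e^{-x_1}A)\;e^{(\l,X')}W(z')
\prod_{k=1}^N\exp\big(-(\t-\l_k)\xi_k-e^{-\xi_k}\big).
\]
Taking $\l=0$ gives the density in (1). It is at least $\exp(-e^{-x_1}A)$, which gives the bound on the
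distance. The function $j_\t(x)$ is continuous in $(\t,x)$ and increases to $1$ with $x_1$, so (2)
follows from Dini's theorem. For (3), integrate the identity and use dominated convergence.
\end{proof}

We record two consequences. First, iterating (3) gives
$\psi_\mu(x)\le e^{(\mu,x)}\prod_{i<j}\G(\mu_i-\mu_j)$ for real $\mu_1>\cdots>\mu_N$. Since $\psi_\mu$
is convex and symmetric in real $\mu$, we have $\psi_0\le\psi_\mu$ when $|\mu|=0$. Hence
\begin{equation}\label{growth}
\psi_0(x)\le Ce^{C\|x\|}.
\end{equation}
Secondly, we recover the eigenvalue relation for the Baxter operator of~\cite{glo}.

\begin{cor}\label{baxter}
For $\t>0$ there is a Markov kernel $K_\t$ on $\R^N$ such that
\[
K_\t\phi_\l=\phi_\l\prod_{k=1}^N\frac{\G(\t-\l_k)}{\G(\t)},\qquad\l\in i\R^N .
\]
\end{cor}

\begin{proof}
As $x_1\to\infty$, $Q((x_1,x'),y)$ increases to a limit $B(x',y)$. By symmetry and~\eqref{giv},
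\[
e^{-\t x_1}\psi_{(\t,\l)}(x)=e^{-\t x_1}\psi_{(\l,\t)}(x)=\int_{\R^N}Q(x,y)\,e^{\t(|x'|-|y|)}\psi_\l(y)\,dy .
\]
Let $x_1\to\infty$, using monotone convergence for $\l=0$ and then dominated convergence for
$\l\in i\R^N$. Proposition~\ref{col}(3) shows that we can take
\[
K_\t(x',dy)=\G(\t)^{-N}B(x',y)\,e^{\t(|x'|-|y|)}\,\frac{\psi_0(y)}{\psi_0(x')}\,dy .\qedhere
\]
\end{proof}

\subsection{Uniqueness of mixtures}

We use the Plancherel theorem for Whittaker functions~\cite{sts,kl}, in the form given
in~\cite[Section 2]{noc}. It states that $\hat h(s)=\int h\,\psi_{is}\,dx$ defines an isometry from
$L^2(\R^N,dx)$ into $L^2(\R^N,m_N(s)ds)$, where
\[
m_N(s)=\frac1{(2\pi)^NN!}\prod_{j<k}\frac{(s_j-s_k)\sinh\pi(s_j-s_k)}{\pi}.
\]

\begin{prop}\label{inj}
A probability measure $M$ on $\R^N$ is determined by the integrals $\int\phi_\l\,dM$, $\l\in i\R^N$.
\end{prop}

\begin{proof}
Let $B$ be a Brownian motion in $\R^N$ and consider the Feynman--Kac semigroup
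\[
T_\epsilon h(x)=\E_x\Big[h(B_\epsilon)\exp\Big(-\sum_i\int_0^\epsilon e^{B^{i+1}_r-B^i_r}dr\Big)\Big].
\]
It has a symmetric kernel and is a contraction of $L^2$. By It\^o's formula, \eqref{toda}
and~\eqref{growth}, we have $T_\epsilon\psi_{is}=e^{-\epsilon\|s\|^2/2}\psi_{is}$.

Let $h$ be continuous with compact support. Then $T_\epsilon h$ is continuous, lies in $L^2$, and is
integrable against $\psi_0$. Its transform is $e^{-\epsilon\|s\|^2/2}\hat h(s)$. Pairing with test
functions and using the isometry, we find
\[
T_\epsilon h(x)=\int e^{-\epsilon\|s\|^2/2}\,\hat h(s)\,\psi_{-is}(x)\,m_N(s)\,ds .
\]
Since $\hat h$ is bounded and $|\psi_{-is}|\le\psi_0$, Fubini's theorem gives
\begin{equation}\label{inv}
\int\frac{T_\epsilon h}{\psi_0}\,dM=\int e^{-\epsilon\|s\|^2/2}\,\hat h(s)\Big(\int\phi_{-is}\,dM\Big)m_N(s)\,ds .
\end{equation}
As $\epsilon\to0$ we have $T_\epsilon h\to h$ pointwise, and $|T_\epsilon h|/\psi_0\le\sup|h/\psi_0|$. So
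the left side tends to $\int(h/\psi_0)\,dM$, and these numbers determine $M$.
\end{proof}

\section{Gibbs measures and their exponential tilts}

In this section we reduce the classification to a question about laws on $\R$, and show that a gamma
factor can be split off whenever the Laplace transform is not entire.

A probability measure $\P$ on infinite arrays $z=(z_1,z_2,\ldots)$ is a \emph{Gibbs measure} if, for
each $N$, the law of $(z_1,\ldots,z_N)$ is $\int\sigma^xM_N(dx)$, where $M_N$ is the law of $z_N$.
Because $W$ is a product over consecutive rows, $\sigma^{z_N}$ is then also the conditional law of the
first $N$ rows given $z_N,z_{N+1},\ldots$. The Gibbs measures form a convex set. Conditioning on an event
of the tail field $\bigcap_N\sigma(z_N,z_{N+1},\ldots)$ preserves the Gibbs property, so this field is
trivial under an extreme Gibbs measure.

\subsection{Extreme points}

Call a law $\nu$ on $\R$ \emph{admissible} if there is a Gibbs measure under which $X_1,X_2,\ldots$ are
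independent with law $\nu$. We write $F(\l)=\int e^{\l x}\nu(dx)$ wherever the integral converges
absolutely.

\begin{prop}\label{ext}
\begin{enumerate}
\item A Gibbs measure is determined by the law of its type. It is extreme if, and only if, the $X_k$ are
independent and identically distributed.
\item A law $\nu$ is admissible if, and only if, for each $N$ there is a probability measure $M_N$ on
$\R^N$ with
\begin{equation}\label{pos}
\int\phi_\l\,dM_N=F(\l_1)\cdots F(\l_N),\qquad\l\in i\R^N .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Under a Gibbs measure, $\int\phi_\l\,dM_N=\E\exp(\sum_{k\le N}\l_kX_k)$. Proposition~\ref{inj} now gives
the first assertion, and the necessity of~\eqref{pos} is clear.

By Lemma~\ref{row}, the sequence $X$ is exchangeable. Its tail field is contained in that of $z$. If the
measure is extreme, de Finetti's theorem therefore shows that the $X_k$ are independent. Conversely,
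product laws are extreme among exchangeable laws, and the map from a Gibbs measure to the law of its type
is affine and injective. This proves (1).

Suppose that~\eqref{pos} holds. Under $\int\sigma^xM_N(dx)$, the law of the row $z_{N-1}$ integrates
$\phi_\l$, $\l\in i\R^{N-1}$, to $\int\phi_{(\l,0)}dM_N$. By Proposition~\ref{inj} this law is $M_{N-1}$.
The measures $\int\sigma^xM_N(dx)$ are thus consistent, and they define the required Gibbs measure.
\end{proof}

\begin{example}\label{gauss}
Let $B$ be a standard Brownian motion in $\R^N$ and $t>0$. O'Connell~\cite[Theorem 3.1]{noc} constructs a
functional $\mathcal TB(t)\in\R^N$ such that $\E[e^{(\l,B(t))}\mid\mathcal TB(t)=x]=\phi_\l(x)$. Its law
satisfies~\eqref{pos} with $F(\l)=e^{t\l^2/2}$. So the centred Gaussian law with variance $t>0$ is
admissible. On the other hand, an admissible law has no atoms, because $X_1=z_{1,1}$ has a density given
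$z_2$.
\end{example}

\begin{lem}\label{stable}
The set of admissible laws is stable under translations, under the reflection $x\mapsto-x$, and under
convolution with the law of $\log\gamma_\t$ or of $-\log\gamma_\t$.
\end{lem}

\begin{proof}
The maps $z_{k,i}\mapsto z_{k,i}+c$ and $z_{k,i}\mapsto-z_{k,k+1-i}$ preserve $W$. They send $X_k$ to
$X_k+c$ and to $-X_k$. For convolution with $\pi_\t$, replace $M_N$ by $M_NK_\t$ in~\eqref{pos}. The
remaining case follows by reflection.
\end{proof}

\begin{lem}\label{fkg}
Let $\P$ be the extreme Gibbs measure attached to an admissible law $\nu$. Let $\varphi$ and $\chi$ be
non-negative functions of finitely many entries of $z$.
\begin{enumerate}
\item If $\varphi,\chi$ are both increasing or both decreasing, then
$\E[\varphi\chi]\ge\E\varphi\,\E\chi$. If one is increasing and the other decreasing, the inequality is
reversed.
\item The law $\nu$ has a log-concave density. In particular, $F$ is finite near $0$. If
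$\b=\sup\{r:F(r)<\infty\}$ is finite, then $F(\t)\to\infty$ as $\t\uparrow\b$.
\end{enumerate}
\end{lem}

\begin{proof}
Since the tail field is trivial, reverse martingale convergence gives $\sigma^{z_N}(\varphi)\to\E\varphi$
almost surely, for bounded $\varphi$. The mixed derivative of $-e^{u-v}$ is positive, so $\sigma^x$
satisfies the FKG inequality~\cite{kr}. For bounded increasing $\varphi,\chi$ we get
\[
\E[\varphi\chi]\ge\E\big[\sigma^{z_N}(\varphi)\,\sigma^{z_N}(\chi)\big]\longrightarrow\E\varphi\,\E\chi .
\]
The other cases of (1) follow by changing signs and by truncation.

The function $W$ is log-concave. By Pr\'ekopa's theorem~\cite{pre}, so is the law of $X_1$ under
$\sigma^{z_N}$, and almost surely this law converges weakly to $\nu$. Thus $\nu$ is log-concave. Having no
atoms, it has a log-concave density $g$. If $\b<\infty$, the slope of $\log g$ decreases to $-\b$ at
$+\infty$. Then $e^{\b x}g(x)$ is non-decreasing and $F(\b)=\infty$, and we conclude by monotone
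convergence.
\end{proof}

\subsection{Removing a column}

\begin{prop}\label{remove}
Let $\nu$ be admissible, and suppose that $\b=\sup\{r:F(r)<\infty\}$ is finite. Then $\nu=\pi_\b*\nu'$,
where $\nu'$ is admissible.
\end{prop}

\begin{proof}
Let $\P$ be the Gibbs measure attached to $\nu$. We let $\t$ increase to $\b$ along a sequence of positive
numbers, and work under
\[
\P_\t=F(\t)^{-1}e^{\t X_1}\,\P .
\]
We write $Y\le O(1)$ if $\sup_\t\P_\t(Y>R)\to0$ as $R\to\infty$. Under $\P_\t$, the variables
$X_2,X_3,\ldots$ are still independent with law $\nu$. For $R>0$ we have
$\P_\t(X_1\le R)\le e^{\b R}/F(\t)$, so $X_1\to\infty$ in probability by Lemma~\ref{fkg}(2). Since
$e^{\t X_1}=e^{\t z_{1,1}}$ is increasing, Lemma~\ref{fkg}(1) gives
$\P_\t(z_{k,i}<-R)\le\P(z_{k,i}<-R)$. That is,
\begin{equation}\label{below}
-z_{k,i}\le O(1)\qquad\text{for all }k,i .
\end{equation}

\emph{The first column follows its first entry.} Put $u_0=0$ and, for $k\ge1$,
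\[
u_k=e^{z_{k,1}-z_{k+1,1}},\qquad v_k=e^{z_{k+1,2}-z_{k,1}} .
\]
Given all other entries, $y=z_{k,1}$ has a density $\rho$ with
\[
(\log\rho)'(y)=\t\,\mathbf 1_{k=1}-u_k+v_k+u_{k-1}.
\]
Here $u_k$ is proportional to $e^y$, and $v_k+u_{k-1}$ is proportional to $e^{-y}$. Let
$L\ge(1+\b)^2$ and $d=\frac12\log L$. If $u_k>L(1+v_k+u_{k-1})$ at the point $y$, then
$(\log\rho)'\le\b-\sqrt L\le-1$ on $[y-d,y]$, and so $\rho(y)\le e^{-d}\rho(y-d)$. Integrating over such
$y$,
\begin{equation}\label{tail}
\P_\t\big(u_k>L(1+v_k+u_{k-1})\big)\le L^{-1/2}.
\end{equation}

We show by induction that $u_k\le O(1)$ for all $k$. Suppose that this holds for all smaller indices.
Then $X_1-z_{k,1}=\sum_{1\le l<k}\log u_l\le O(1)$. Also $|z_{k+1}|-X_1=X_2+\cdots+X_{k+1}\le O(1)$.
Together with~\eqref{below}, this gives
\[
\log\frac{v_k}{u_k}=|z_{k+1}|-\sum_{i\ge3}z_{k+1,i}-2z_{k,1}\le-X_1+O(1).
\]
Hence $v_k/u_k\to0$ in probability. By~\eqref{tail} and the induction hypothesis,
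$u_k/(1+v_k)\le O(1)$. Multiplying, we see that $v_k/(1+v_k)\to0$ in probability. Therefore $v_k\to0$ in
probability and $u_k\le O(1)$.

\emph{The rest of the array is tight.} Define $\xi_k$ and $z'$ by~\eqref{split}, for all $k$. We have
shown that $-\xi_k=\log u_k\le O(1)$, and $-z'_{k,i}\le O(1)$ by~\eqref{below}. On the other hand,
\[
\xi_1+\cdots+\xi_k+|z'_k|=X_2+\cdots+X_{k+1}
\]
has a law which does not depend on $\t$. It follows that each $\xi_k$ and each $z'_{k,i}$ is tight. We
pass to a subsequence along which $(\xi,z')$ converges in law, for the product topology.

\emph{The exponential functional disappears.} Fix $N$. Under $\P_\t$, the conditional law of the first
$N+1$ rows given $z_{N+1}=x$ is proportional to $e^{\t X_1}\sigma^x$. The vector $z'_N$ is tight, and
$z_{N+1,1}=X_1+\xi_1+\cdots+\xi_N\to\infty$ in probability. By Proposition~\ref{col}(2),
$j_\t(z_{N+1})\to1$ in probability. Proposition~\ref{col}(1) and the continuity of $x'\mapsto\sigma^{x'}$
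now show that, in the limit, $(\xi_1,\ldots,\xi_N,z'_1,\ldots,z'_N)$ has law
\[
\pi_\b^{\otimes N}\otimes\int\sigma^{x'}M'_N(dx'),
\]
where $M'_N$ is the limiting law of $z'_N$. Thus the limiting law of $z'$ is a Gibbs measure, and $\xi$ is
independent of $z'$.

Finally, by~\eqref{types}, the variables $\xi_k+X'_k$ are independent with law $\nu$. In the limit we
therefore have
\[
\E\exp\Big(\sum_{k\le N}\l_kX'_k\Big)=\prod_{k\le N}\frac{F(\l_k)\,\G(\b)}{\G(\b-\l_k)},\qquad\l\in i\R^N .
\]
So the $X'_k$ are independent with a common law $\nu'$, and $\nu=\pi_\b*\nu'$.
\end{proof}

\section{Moments and total positivity}

In this section we consider admissible laws for which $F$ is finite on a neighbourhood of $[-1,1]$. We
compute some exponential moments of the array, and use them to treat the case where no gamma factor is
left.

\subsection{Toeplitz determinants}

We need the difference equations for Whittaker functions in the spectral variable
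(see~\cite{kl,bab,vde}). In the normalisation~\eqref{giv} they read, for distinct $\l_1,\ldots,\l_N$,
\begin{equation}\label{pieri}
e^{x_1+\cdots+x_k}\,\psi_\l(x)=\sum_{I}\ \prod_{i\in I,\ j\notin I}\frac1{\l_i-\l_j}\ \psi_{\l+e_I}(x).
\end{equation}
The sum is over the subsets $I\subset\{1,\ldots,N\}$ with $k$ elements, and $e_I$ is the indicator vector
of $I$. Set
\[
f(w)=\frac{F(w+1)}{F(w)} .
\]
For $\mu\in\{0,-1\}$, expand $f(\mu+w)=\sum_{n\ge0}f_n(\mu)w^n$, and put $f_n(\mu)=0$ for $n<0$. Define
\[
D_{N,0}(\mu)=1,\qquad D_{N,k}(\mu)=\det\big[f_{N-k+j-i}(\mu)\big]_{i,j=1}^k,\qquad1\le k\le N .
\]

\begin{prop}\label{mom}
For $0\le k\le N$ and $\mu\in\{0,-1\}$,
\[
\E\exp\big(z_{N,1}+\cdots+z_{N,k}+\mu|z_N|\big)=F(\mu)^ND_{N,k}(\mu).
\]
In particular, $D_{N,k}(\mu)>0$.
\end{prop}

\begin{proof}
Take distinct real $\l_j$ near $\mu$. Divide~\eqref{pieri} by $\psi_0$ and integrate against $M_N$. Every
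term on the right is integrable, and we obtain
\[
\E\,e^{z_{N,1}+\cdots+z_{N,k}+(\l,X)}=\prod_{j=1}^NF(\l_j)\ \sum_I\
\frac{\prod_{i\in I}f(\l_i)}{\prod_{i\in I,\,j\notin I}(\l_i-\l_j)} .
\]
The left side is convex in $\l$ and finite on a dense subset of a neighbourhood of $(\mu,\ldots,\mu)$. It
is therefore finite and continuous there.

Let $h_1,\ldots,h_N$ be the functions
\[
1,\ w,\ \ldots,\ w^{N-k-1},\quad f(\mu+w),\ wf(\mu+w),\ \ldots,\ w^{k-1}f(\mu+w),
\]
and put $w_j=\l_j-\mu$. By Laplace's expansion, the sum over $I$ equals $\det[h_i(w_j)]/\det[w_j^{i-1}]$.
As $w\to0$, this ratio tends to the determinant of the coefficients of $1,w,\ldots,w^{N-1}$ in
$h_1,\ldots,h_N$. That matrix is block triangular, with determinant $D_{N,k}(\mu)$.
\end{proof}

\begin{cor}\label{bounds}
For $1\le k\le N$,
\[
\E\,e^{z_{N,k}}\le\frac{D_{N,k}(0)}{D_{N,k-1}(0)},\qquad
\E\,e^{-z_{N,k}}\le\frac{D_{N,k-1}(-1)}{D_{N,k}(-1)} .
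\]
For $k<N$ we also have $\E\,e^{z_{N,k}-z_{N,k+1}}\le\E\,e^{z_{N,k}}\ \E\,e^{-z_{N,k+1}}$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{fkg}(1) to the increasing functions $e^{z_{N,k}}$ and $e^{z_{N,1}+\cdots+z_{N,k-1}}$,
then to the decreasing functions $e^{-z_{N,k}}$ and $e^{-z_{N,k+1}-\cdots-z_{N,N}}$. The expectations of
the second factors and of the products are given by Proposition~\ref{mom}. The last inequality is the
reversed case of the lemma.
\end{proof}

\begin{example}\label{brown}
Suppose $f(w)=Ce^{tw}$ with $t>0$. The Jacobi--Trudi and hook length formulas give
\[
D_{N,k}(\mu)=(Ce^{t\mu})^k\,t^{k(N-k)}\prod_{i=0}^{k-1}\frac{i!}{(N-k+i)!},
\]
and consequently
\begin{equation}\label{ratio}
\frac{D_{N,k}(0)}{D_{N,k-1}(0)}\cdot\frac{D_{N,k}(-1)}{D_{N,k+1}(-1)}=\frac{t^2e^t}{k(N-k)} .
\end{equation}
The function $f$ does not determine the law. For $0<\epsilon\le e^{-2\pi^2}$, the function
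$e^{\l^2/2}(1+\epsilon\cos2\pi\l)/(1+\epsilon)$ is the Laplace transform of a probability density, and it
has the same $f$ as the standard Gaussian.
\end{example}

\subsection{Entire Laplace transforms}

A sequence $(f_n)_{n\ge0}$ with $f_0>0$ is \emph{totally positive} if all minors of the upper triangular
matrix $[f_{j-i}]$ are non-negative. We use two classical facts.
\begin{itemize}
\item[(a)] Consider a finite upper triangular matrix. If every minor formed from the first $k$ rows and
$k$ consecutive columns is positive, for every $k$, then all its minors are
non-negative~\cite{cry,pin}.
\item[(b)] A sequence is totally positive if, and only if,
\[
\sum_nf_nw^n=f_0\,e^{tw}\,\frac{\prod_i(1+a_iw)}{\prod_j(1-b_jw)}
\]
near $0$, where $t,a_i,b_j\ge0$ and $\sum a_i+\sum b_j<\infty$~\cite{asw,ed}.
\end{itemize}

\begin{prop}\label{entire}
Let $\nu_n$ be admissible laws whose Laplace transforms $F_n$ are finite on $(-R_n,R_n)$, where
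$R_n\to\infty$. If $F_n\to F$ locally uniformly on $\C$, then $F(\l)=e^{c\l+t\l^2/2}$ for some $c\in\R$
and $t\ge0$.
\end{prop}

\begin{proof}
The function $F$ is entire. It inherits from the $F_n$ the inequalities $F(r)\ge e^{rF'(0)}$ and
$|F(r+is)|\le F(r)$ for real $r,s$, and it is log-convex on $\R$.

For large $n$, Proposition~\ref{mom} and (a) show that the Taylor coefficients of $F_n(w+1)/F_n(w)$ at $0$
form a totally positive sequence. The same is then true for $f(w)=F(w+1)/F(w)$. This function is
meromorphic, with neither zeros nor poles on $\R$, so (b) gives
\begin{equation}\label{shift}
F(w+1)=Ce^{tw}F(w),\qquad C>0,\ t\ge0 .
\end{equation}
If $t=0$, then the convex function $\log F$ has constant increments over unit intervals. It is affine,
and we are done.

Suppose $t>0$. By~\eqref{shift}, $\log|F(\l)|\le\log F(\Re\l)\le C'(1+|\l|^2)$. By Hadamard's theorem, it
suffices to prove that $F$ has no zeros. Fix $\l=r+is$, put $K=1+2s^2$, and take $N\ge2$. Let $\P_n$ be
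the Gibbs measure attached to $\nu_n$. We apply Lemma~\ref{row} to the row $N-1$. Let $\mathcal G$ be
generated by the rows $z_1,\ldots,z_{N-2},z_N$, and set
\[
S=X_{N-1}+X_N,\qquad V_i=\E_n[U_i^2\mid\mathcal G],\qquad V=\sum_iV_i,\qquad
\mathcal E=\{\kappa_i\ge K\text{ for all }i\}.
\]
Since $X_{N-1}$ and $X_N$ are independent with law $\nu_n$, we have
$\E_nV=\frac12\operatorname{Var}(\nu_n)$ and, for large $n$,
\[
|F_n(\l)|^2=\E_n\,e^{rS+is(X_{N-1}-X_N)}=\E_n\Big[e^{rS}\prod_i\E_n[\cos(2sU_i)\mid\mathcal G]\Big].
\]

Integration by parts gives $\E_n[2\kappa_iU_i\sinh U_i\mid\mathcal G]=1$, so that $V_i\le1/(2\kappa_i)$.
On $\mathcal E$ we then have $2s^2V_i\le\frac12$, and
\[
\E_n[\cos(2sU_i)\mid\mathcal G]\ge1-2s^2V_i\ge e^{-4s^2V_i}.
\]
Off $\mathcal E$, the product is at least $-1\ge e^{-4s^2V}-2$. By the inequalities of Jensen and
Cauchy--Schwarz,
\begin{equation}\label{lower}
|F_n(\l)|^2\ge\exp\big(2rF_n'(0)-2s^2\operatorname{Var}(\nu_n)\big)-2F_n(2r)\,\P_n(\mathcal E^c)^{1/2}.
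\end{equation}

Now $\kappa_i^2\ge e^{z_{N,i+1}-z_{N,i}}$, so Markov's inequality gives
\[
\P_n(\mathcal E^c)\le K^2\sum_{k=1}^{N-1}\E_n\,e^{z_{N,k}-z_{N,k+1}}.
\]
We bound the right side by Corollary~\ref{bounds}. For fixed $N$, the determinants attached to $F_n$
converge to those of Example~\ref{brown}. By~\eqref{ratio},
\[
\limsup_{n\to\infty}\P_n(\mathcal E^c)\le K^2t^2e^t\sum_{k=1}^{N-1}\frac1{k(N-k)}
\le\frac{2K^2t^2e^t(1+\log N)}N .
\]
Let $n\to\infty$ and then $N\to\infty$ in~\eqref{lower}. The means and variances of the $\nu_n$ converge,
so the first term has a positive limit, while the second tends to zero. Hence $F(\l)\ne0$.
\end{proof}

\section{The classification of Gibbs measures}

Let $\Omega$ be the set of quadruples $\omega=(c,t,\a,\b)$ with the following properties.
\begin{enumerate}
\item $c\in\R$ and $t\ge0$.
\item $\a$ and $\b$ are non-decreasing sequences of positive numbers, possibly finite or empty, with
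$\sum_i1/\a_i+\sum_j1/\b_j<\infty$.
\item Either $t>0$, or at least one of the two sequences is infinite.
\end{enumerate}
Write $F_\omega$ for the function~\eqref{list}. The product formula for the gamma function gives
\[
\log G_\t(\l)=\sum_{n\ge0}\Big(\frac\l{\t+n}-\log\Big(1+\frac\l{\t+n}\Big)\Big).
\]
It follows that
\begin{equation}\label{G}
\operatorname{Var}(\log\gamma_\t)\ge\frac1\t,\qquad\text{and}\qquad
|\log G_\t(\l)|\le\frac{2|\l|^2}\t\quad\text{if }\t\ge1,\ |\l|\le\frac\t2 .
\end{equation}
So $F_\omega$ is meromorphic and has no zeros. Near the imaginary axis it is the Laplace transform of a
probability measure $\nu_\omega$, the law of a convergent sum of independent variables.

\begin{thm}\label{main}
A law on $\R$ is admissible if, and only if, it equals $\nu_\omega$ for some $\omega\in\Omega$, and
$\omega$ is then unique. Consequently, the extreme Gibbs measures are in bijection with $\Omega$. The
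measure $\P_\omega$ is characterised by
\[
\E_\omega\,\frac{\psi_\l(z_N)}{\psi_0(z_N)}=\prod_{k=1}^NF_\omega(\l_k),\qquad N\ge1,\ \l\in i\R^N ,
\]
and every Gibbs measure is a mixture of the $\P_\omega$, in a unique way.
\end{thm}

\begin{proof}
\emph{Necessity.} Let $\nu_0$ be admissible. We construct admissible laws $\nu_n$, all with the same mean.
By Lemma~\ref{fkg}(2), the Laplace transform $F_n$ of $\nu_n$ is finite on a maximal open interval
containing $0$. If this interval is $\R$, we stop. Otherwise, let $\t_{n+1}$ be the distance from $0$ to
its nearer endpoint. Apply Proposition~\ref{remove} to $\nu_n$, or to its reflection if that endpoint is
negative. After a translation we obtain an admissible law $\nu_{n+1}$ with
\[
F_n(\l)=G_{\t_{n+1}}(\pm\l)\,F_{n+1}(\l).
\]
This identity expresses a convolution, so the interval for $F_{n+1}$ contains the one for $F_n$. Variances
add under convolution. By~\eqref{G}, therefore, $\sum_n1/\t_n\le\operatorname{Var}(\nu_0)<\infty$.

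Suppose that the construction stops at step $n$. Proposition~\ref{entire}, applied to a constant sequence,
shows that $\nu_n$ is Gaussian. Its variance is positive because it has no atoms. So $\nu_0=\nu_\omega$
for some $\omega\in\Omega$.

Suppose that it never stops. Then $\t_n\to\infty$, and $F_n$ is finite on $(-\t_{n+1},\t_{n+1})$. For
$m\ge n$ we have $F_m=F_n/\prod_{n<l\le m}G_{\t_l}(\pm\,\cdot)$. By~\eqref{G}, the $F_m$ converge locally
uniformly on $\C$. By Proposition~\ref{entire} the limit is $e^{c\l+t\l^2/2}$. Again $\nu_0=\nu_\omega$,
this time with infinitely many gamma factors.

\emph{Sufficiency.} Let $\omega\in\Omega$. Only finitely many of the $\a_i,\b_j$ are smaller than $2$, and
these can be restored at the end using Lemma~\ref{stable}. So we assume that all of them are at least $2$.
Let $\omega_n$ be obtained by keeping the first $n$ terms of each sequence and replacing $t$ by $t+1/n$.
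By Example~\ref{gauss} and Lemma~\ref{stable}, $\nu_{\omega_n}$ is admissible. Moreover
$F_{\omega_n}\to F_\omega$ locally uniformly in the strip $|\Re\l|<2$.

We claim that the determinants $D_{N,k}(\mu)$ attached to $F_\omega$ are positive. For $\mu\in\{0,-1\}$,
\[
f(\mu+w)=f(\mu)\,e^{tw}\,\frac{\prod_i(1+a_iw)}{\prod_j(1-b_jw)},\qquad
a_i=\frac1{\a_i+\mu},\quad b_j=\frac1{\b_j-1-\mu},
\]
and $f(\mu)>0$. Each factor generates a totally positive sequence. By the Cauchy--Binet formula, omitting
factors with constant term $1$ can only decrease the determinant. If $t>0$ we keep $e^{tw}$, and the claim
follows from Example~\ref{brown}. If $\b$ is infinite we keep $k$ factors of the denominator, which gives
$f(\mu)^k(b_1\cdots b_k)^{N-k}$ by the Jacobi--Trudi formula. If $\a$ is infinite we keep $N-k$ factors of
the numerator, which gives $f(\mu)^k(a_1\cdots a_{N-k})^k$. This proves the claim.

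By Corollary~\ref{bounds}, the expectations $\E_{\omega_n}e^{\pm z_{N,k}}$ are thus bounded in $n$. For
each $N$, the laws of $z_N$ under $\P_{\omega_n}$ are tight. For $\l\in i\R^N$ the function $\phi_\l$ is
bounded and continuous, so any limit point satisfies~\eqref{pos} with $F=F_\omega$. Hence $\nu_\omega$ is
admissible.

\emph{Uniqueness and mixtures.} The poles of $F_\omega$ lie at the points $-\a_i-n$ and $\b_j+n$, where
$n=0,1,\ldots$. Counted with multiplicity, they determine $\a$ and $\b$. The mean and variance then
determine $c$ and $t$. The description of the extreme points follows from Proposition~\ref{ext}. Every
Gibbs measure is a mixture of extreme ones, by the general theory~\cite{dyn}. The mixing measure is unique
because it is determined by the de Finetti measure of the type.
\end{proof}

\begin{cor}
Under $\P_\omega$, the row $z_N$ has density
\[
\psi_0(x)\int_{\R^N}\psi_{is}(x)\prod_{k=1}^NF_\omega(-is_k)\,m_N(s)\,ds .
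\]
\end{cor}

\begin{proof}
For real $s$ we have $|G_\t(is)|\le1$ and, by Stirling's formula, $|G_\t(is)|\le C_\t e^{-|s|}$. By
condition (3), $F_\omega(is)$ decays faster than any exponential. We may therefore let $\epsilon\to0$
under the integral on the right of~\eqref{inv}, and then apply Fubini's theorem.
\end{proof}

\section{The case $N=2$}

In Schoenberg's theory, total positivity of order two amounts to log-concavity. We finish by identifying
the corresponding class here, that is, the laws for which~\eqref{pos} can be solved when $N=2$.

By Lemma~\ref{row}, under $\sigma^x$ we have $X_1+X_2=x_1+x_2$, and $(X_1-X_2)/2$ has density
\[
\frac{e^{-2\kappa\cosh u}}{2K_0(2\kappa)},\qquad\kappa=e^{(x_2-x_1)/2},
\]
where $K_0$ is the Macdonald function. The pair $(x_1+x_2,\kappa)$ ranges over all of
$\R\times(0,\infty)$. Suppose that $\nu$ has a density $g$. Then~\eqref{pos} can be solved for $N=2$
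exactly when, for almost every $m$, the function
\[
u\mapsto g(m+u)\,g(m-u)
\]
agrees almost everywhere with a mixture of the functions $e^{-2\kappa\cosh u}$. By Bernstein's theorem,
this says that it is a completely monotone function of $\cosh u$. Equivalently, the density of $e^{X_1}$
is hyperbolically completely monotone in the sense of Bondesson~\cite{bon}. The conditions~\eqref{pos} for
$N=2,3,\ldots$ thus define a decreasing sequence of classes. It begins with Bondesson's class, and
Theorem~\ref{main} identifies its intersection.

\begin{example}
Suppose that $g(x)$ is proportional to $e^{-2\cosh x}$, so that $e^{X_1}$ has a generalised inverse
Gaussian law. Then $g(m+u)g(m-u)$ is proportional to $e^{-4\cosh m\cosh u}$. So~\eqref{pos} holds for
$N=2$, with $M_2$ carried by the curve
\[
e^{(x_2-x_1)/2}=2\cosh\frac{x_1+x_2}2 .
\]
The Laplace transform $F(\l)=K_\l(2)/K_0(2)$ is entire and is not Gaussian. By Theorem~\ref{main}, there
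is an $N$ for which $K_{\l_1}(2)\cdots K_{\l_N}(2)$ is not a positive mixture of Whittaker functions.
\end{example}

\end{document}
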